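\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\bT}{\mathbb T}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}

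\title[Littlewood polynomials with few roots in the disk]{Very few Littlewood polynomials have few roots inside the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $k\le n/2$, the number of polynomials $\sum_{j=0}^{n-1}\pm z^j$ with at most $k$ roots inside the unit disk lies between $2^k$ and $\exp\big(C(k+1)\log^9\frac{2n}{k+1}\big)$. By the same method, the number of integer polynomials of degree at most $d$ and Mahler measure at most $T$ is subexponential in $d$ if and only if $T=o(\sqrt d)$, with a power saving in the exponent when $T\le d^{1/2-\eps}$. This improves the bound $T^{(1+o(1))d}$ of Dubickas and Konyagin.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{Littlewood polynomial} of length $n\ge2$ we mean one of the $2^n$ polynomials
\[
P(z)=\sum_{j=0}^{n-1}x_jz^j,\qquad x_j\in\{-1,1\}.
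\]
Pick $P$ uniformly at random and let $\nu_n(\bD)$ be the number of its roots in the open unit disk $\bD$, counted with multiplicity. Answering a question from Hayman's book \cite[Problem~4.15]{hayman}, Yakir \cite{yakir} showed that $\nu_n(\bD)/n\to1/2$ in probability. Kawada \cite{kawada} has recently given a proof of almost sure convergence and found the asymptotics of the variance.

These results describe a typical polynomial. To count the polynomials with far fewer than $n/2$ roots in $\bD$, one has to estimate probabilities which can be almost as small as $2^{-n}$. Earlier work in this range is about examples and classification. Borwein and Choi \cite{borwein_choi} studied Littlewood polynomials with no roots in $\bD$, and Mukunda \cite{mukunda} classified those which define Pisot numbers. Borwein, Choi, Ferguson and Jankauskas \cite{bcfj}, and then Hare and Jankauskas \cite{hare_jankauskas}, constructed examples with a prescribed number of roots in $\bD$. Our main result determines the logarithm of the count at every scale, up to logarithmic factors.

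\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all integers $n\ge2$ and $0\le k\le n/2$,
\[
2^k\le 2^n\,\bP\big(\nu_n(\bD)\le k\big)\le\exp\Big(C(k+1)\log^9\frac{2n}{k+1}\Big).
\]
The upper bound also holds for the number of polynomials of degree less than $n$ with coefficients in $\{-1,0,1\}$, non-zero constant term and at most $k$ roots in $\bD$.
\end{theorem}

Thus only $e^{o(n)}$ Littlewood polynomials have $o(n)$ roots in $\bD$. For fixed $\beta\in(0,1)$ there are $\exp(n^{\beta+o(1)})$ of them with at most $n^\beta$ roots there, and for bounded $k$ the count is at most quasi-polynomial in $n$. We have not tried to optimize the exponent $9$.

The proof goes through the Mahler measure, which we need for vector-valued functions as well. Let $\mu$ be the normalized length measure on the unit circle $\bT$. For a non-zero function $S$ in the Hardy space $H^2(\bC^q)$ put
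\[
M(S):=\exp\int_{\bT}\log|S|\dd\mu,
\]
where $|\cdot|$ is the Euclidean norm. For a scalar polynomial this is the usual Mahler measure. We write $a\cdot b=\sum_i a_ib_i$, without complex conjugation. The next lemma is behind all of our upper bounds. It says that in a family of small Mahler measure each coefficient can be guessed from the earlier ones, with a small total error.

\begin{lemma}\label{lemma:prediction}
Let $\cX\subset\bZ^N$ be finite and let $v_0,\dots,v_{N-1}\in\bC^q$. Suppose that to each $x=(x_0,\dots,x_{N-1})\in\cX$ there corresponds a non-zero $S^x\in H^2(\bC^q)$ with $M(S^x)\le R$, and that
\begin{equation}\label{eq:triangular}
S^x-S^y\equiv(x_m-y_m)\,v_mz^m\pmod{z^{m+1}}
\end{equation}
whenever $0\le m<N$ and $x_j=y_j$ for all $j<m$. Then there is an injective map $e:\cX\to\bZ^N$ such that, for every $x\in\cX$ and every $a\in H^2(\bC^q)$ with $a\cdot S^x=0$,
\[
\sum_{m=0}^{N-1}|a(0)\cdot v_m|^2\,e_m(x)^2\le4R^2\|a\|_2^2 .
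\]
Moreover, each entry $e_m(x)$ equals $x_m-y_m$ for some $y\in\cX$.
\end{lemma}

The lemma puts no restriction on the size of the coefficients, and so it applies to a classical counting problem. Let $\cN(d,T)$ be the number of non-zero $f\in\bZ[z]$ with $\deg f\le d$ and $M(f)\le T$. Chern and Vaaler \cite{chern_vaaler} found its asymptotics for fixed $d$ as $T\to\infty$. For $T=1$, Boyd and Montgomery \cite{boyd_montgomery} showed that $\log\cN(d,1)$ is asymptotic to a constant times $\sqrt d$. In between, the best published upper bound that we know of is that of Dubickas and Konyagin \cite{dubickas_konyagin}, which gives $\cN(d,T)\le T^{(1+o(1))d}$ as $d\to\infty$, for $T\ge1.33$. Dubickas \cite{dubickas} obtained a subexponential bound for the polynomials whose measure is exactly a given integer below $d^{1/2-\eps}$. We find the order of magnitude of $T$ at which exponential growth begins.

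\begin{theorem}\label{thm:mahler}
\emph{(i)} There is an absolute constant $C$ such that, for $1\le T\le\sqrt d/2$,
\[
\cN(d,T)\le\exp\bigg(\frac{Cd}{\log(\sqrt d/T)}\bigg).
\]
\emph{(ii)} For every $\eps\in(0,\frac12]$ there is $C_\eps$ such that, for all $d\ge1$,
\[
\cN(d,d^{1/2-\eps})\le\exp\big(C_\eps\,d^{1-\eps^2/5}\big).
\]
\end{theorem}

Landau's inequality $M(f)\le\|f\|_2$ gives $\cN(d,T)\ge2^{\lfloor T^2\rfloor}$ for $1\le T\le\sqrt d$. Hence
\[
\cN(d,T)=e^{o(d)}\quad\text{if and only if}\quad T=o(\sqrt d).
\]
Since each polynomial has at most $d$ roots, there are only $e^{o(d)}$ algebraic numbers of degree at most $d$ and Mahler measure $o(\sqrt d)$.

For a random Littlewood polynomial, it is shown in \cite{yakir} that $M(P)/\sqrt n\to e^{-\gamma/2}$ in probability, where $\gamma$ is Euler's constant. By Theorem \ref{thm:mahler}, for every $\eta>0$ there is $\delta>0$ with $\bP(M(P)\le\delta\sqrt n)\le(\frac12+\eta)^n$. Further out in the tail we have a quasi-polynomial bound.

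\begin{theorem}\label{thm:height}
There is an absolute constant $C$ such that, for $n\ge2$ and $T\ge1$, at most $\exp(CT^4\log^4n)$ polynomials of degree less than $n$ with coefficients in $\{-1,0,1\}$ and non-zero constant term have Mahler measure at most $T$.
\end{theorem}

A Littlewood polynomial with $t$ sign changes satisfies $M(P)=M((1-z)P)\le\sqrt{4t+2}$, so the power $T^4$ cannot be lowered below $T^2$. We were not able to close this gap.

Two of our ideas have older sources. Lemma \ref{lemma:prediction} is a Hilbert space, vector-valued relative of the way Dufresnoy and Pisot \cite{dufresnoy_pisot} and Boyd \cite{boyd} used Schur's algorithm to find Pisot numbers one coefficient at a time. The use of many derivatives in Theorem \ref{thm:mahler}(ii) is modelled on the list decoding method of Guruswami and Wang \cite{guruswami_wang}.

Here is the plan of the paper. Section \ref{sec:main} deduces Theorem \ref{thm:main} from Lemma \ref{lemma:prediction}, and Section \ref{sec:mahler} does the same for Theorems \ref{thm:mahler} and \ref{thm:height}. The lemma itself is proved in Section \ref{sec:prediction}. Three auxiliary propositions are stated where they are first needed and are proved in Sections \ref{sec:modulus} and \ref{sec:aux}.

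\subsection*{Notation}
We write $X\lesssim X'$ or $X=\mathcal O(X')$ if $|X|\le CX'$. The constant $C$ is absolute unless we say otherwise, and it may change from line to line. Integrals, norms and convolutions on $\bT$ are taken with respect to $\mu$, and $D:=z\frac{\mathrm d}{\mathrm dz}$. The \emph{$m$-prefix} of a power series is the list of its coefficients of $z^0,\dots,z^{m-1}$.

Every non-zero polynomial $f$ factors as
\begin{equation}\label{eq:factorization}
f=M(f)\,B_f\,e^{H_f},\qquad H_f(z)=\sum_{i=1}^{\deg f}\log(1-\gamma_iz),\quad|\gamma_i|\le1 .
\end{equation}
Here $B_f$ is a finite Blaschke product whose zeros are the roots of $f$ in $\bD$. A root $\alpha$ contributes $\gamma=\bar\alpha$ if $|\alpha|<1$, and $\gamma=1/\alpha$ otherwise. Note that $H_f(0)=0$ and that $H_f\in H^p$ for all $p<\infty$. On $\bT$ we set $u_f:=\re H_f=\log|f|-\log M(f)$.

We use the following standard facts; see \cite{duren} for (a)--(c).
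\begin{itemize}
\item[(a)] For non-zero $S\in H^2(\bC^q)$ let $\phi_S$ be the outer function with modulus $M(S)/|S|$ and $\phi_S(0)=1$. Then $\phi_SS$ is bounded and analytic in $\bD$, and $|\phi_SS|=M(S)$ a.e.\ on $\bT$.
\item[(b)] (Kolmogorov, Smirnov.) If $F\in H^1$ and $F(0)=0$, then $\int|F|^{1/2}\dd\mu\lesssim\|\re F\|_1^{1/2}$. If $F$ is analytic in $\bD$ and $\re F\ge0$, then $\int|F|^{1/2}\dd\mu\lesssim|F(0)|^{1/2}$. We combine these with $\log^+t\le2\sqrt t$.
\item[(c)] A Blaschke product $B=\sum b_jz^j$ of degree $k$ satisfies $DB/B=|B'|$ on $\bT$. Therefore $\sum j|b_j|^2=\|B'\|_1=k$.
\item[(d)] A ball of radius $\rho$ in a real normed space of dimension $t$ has an $\eta$-net with at most $(1+2\rho/\eta)^t$ points.
\end{itemize}
Finally, if $e\in\bZ^N$ and $\sum e_m^2\le E$, then $\sum|e_m|\le t:=\lfloor E\rfloor$. Hence, for $E>0$,
\begin{equation}\label{eq:lattice}
\#\Big\{e\in\bZ^N:\sum e_m^2\le E\Big\}\le2^t\binom{N+t}{t}\le\Big(6+\frac{6N}E\Big)^E .
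\end{equation}

\section{Proof of main result}\label{sec:main}

For Theorem \ref{thm:main} the following scalar form of Lemma \ref{lemma:prediction} is enough.

\begin{corollary}\label{cor:scalar}
Let $\cF\subset\bZ[z]$ be finite, let $U$ be a power series with $U(0)=1$, and let $\lambda>0$. Suppose that for each $P\in\cF$ there is $f\in H^2$ with
\[
f\equiv UP\pmod{z^N},\qquad\int\log^+\frac{|f|}\lambda\dd\mu\le K .
\]
Then the members of $\cF$ have at most $(6+6N/E)^E$ different $N$-prefixes, where $E=16\lambda^2e^{4K}$.
\end{corollary}

\begin{proof}
For each $N$-prefix $x$ choose one $P$ and one $f$, and put $S=S^x=(\lambda,f)$. Then \eqref{eq:triangular} holds with $v_m=(0,1)$, and $M(S)\le R:=\sqrt2\,\lambda e^K$. The vector $a=\lambda^{-1}\phi_S\,(-f,\lambda)$ satisfies $a\cdot S=0$, $a(0)\cdot v_m=1$ and $\|a\|_2\le R/\lambda$. Lemma \ref{lemma:prediction} gives $\sum e_m^2\le4R^4/\lambda^2=E$, and we conclude by \eqref{eq:lattice}.
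\end{proof}

We will apply the corollary with $\lambda$ not much larger than the Mahler measure. So we first observe that few roots in $\bD$ force this measure to be small.

\begin{claim}\label{claim:small_measure}
If $P=\sum_{j<n}x_jz^j\ne0$ has $|x_j|\le1$ for all $j$ and at most $k$ roots in $\bD$, then
\[
M(P)^2\le(2k+1)\log\Big(1+\frac{2n}{2k+1}\Big).
\]
\end{claim}

\begin{proof}
Write $B_P=\sum b_jz^j$. By \eqref{eq:factorization} we have $M(P)=\int P\overline{B_P}\dd\mu=\sum_{j<n}x_j\overline{b_j}$. Cauchy--Schwarz, fact (c) and the convexity of $1/t$ give
\[
M(P)^2\le\sum_{j\ge0}(j+k+1)|b_j|^2\;\sum_{j<n}\frac1{j+k+1}\le(2k+1)\int_{k+1/2}^{n+k+1/2}\frac{\dd t}t .\qedhere
\]
\end{proof}

This does not yet suffice, since $|P|$ may be much larger than $M(P)$ on most of the circle. We need a weight $U$ which cancels the oscillation of $u_P$. The next proposition, proved in Section \ref{sec:modulus}, says that a prefix of $P$ leaves few options for the low frequencies of $u_P$. For $0\le k<n$ we set
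\begin{equation}\label{eq:parameters}
\kappa:=k+1,\qquad Y:=\big\lceil3\log(2n/\kappa)\big\rceil,\qquad\text{so that}\quad2^Y\ge(2n/\kappa)^2 .
\end{equation}

\begin{proposition}\label{prop:modulus}
Let $m$ be a power of two with $16\kappa Y\le m\le n$. There is a real even trigonometric polynomial $V$, with $\widehat V(j)=1$ for $|j|\le m/2$, which has the following property. Let $\cC$ be a set of polynomials of degree less than $n$ with a common $m$-prefix, each having non-zero constant term and at most $k$ roots in $\bD$. Then $\cC$ can be divided into at most $\exp(C\kappa Y^2)$ classes so that
\[
\|V*(u_P-u_Q)\|_1\le C
\]
whenever $P$ and $Q$ are in the same class.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We start with the upper bound. Let $\cF$ be the set of polynomials with coefficients in $\{-1,0,1\}$ described in the theorem. We will show that
\begin{equation}\label{eq:doubling}
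\text{each $m$-prefix extends to at most $\exp(C\kappa Y^8)$ $2m$-prefixes of members of $\cF$,}
\end{equation}
for every $m$ as in Proposition \ref{prop:modulus}. This is enough. Indeed, let $m_0$ be the least power of two with $m_0\ge16\kappa Y$. There are at most $3^{32\kappa Y}$ prefixes of length $m_0$, and after $\mathcal O(Y)$ doublings (possibly none) the length is at least $n$. Hence $|\cF|\le\exp(C\kappa Y^9)$.

To prove \eqref{eq:doubling}, apply Proposition \ref{prop:modulus} to the members of $\cF$ with the given $m$-prefix. It suffices to count the $2m$-prefixes in one class. Let $Q$ be a member of the class with the largest Mahler measure, and put $U=e^{-H_Q}$. For $P$ in the class, write $M=M(P)$ and
\[
G=H_P-H_Q,\qquad G_1=V*G,\qquad G_2=G-G_1 .
\]
Then $G_1$ is a polynomial with $\|\re G_1\|_1\lesssim1$, and $G_2\equiv0\pmod{z^{m/2}}$. In particular $G_2^4\equiv0\pmod{z^{2m}}$. Since $UP=MB_Pe^{G_1}e^{G_2}$, it follows that
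\[
UP\equiv f:=M\,B_P\,e^{G_1}\Big(1+G_2+\frac{G_2^2}2+\frac{G_2^3}6\Big)\pmod{z^{2m}},
\]
and $f\in H^2$. The gain is that $G_2$ now enters polynomially rather than exponentially.

Put $A(t):=1+\log(1+n/t^2)$. As $u_P$ has mean zero and $\|P\|_2^2\le n$, Jensen's inequality gives
\[
\|u_P\|_1=2\int\log^+\frac{|P|}M\dd\mu\le\int\log\Big(1+\frac{|P|^2}{M^2}\Big)\dd\mu\le A(M).
\]
Likewise $\|u_Q\|_1\le A(M(Q))\le A(M)$, by the choice of $Q$. So $\|\re G_2\|_1\lesssim A(M)$, and fact (b) yields
\begin{equation}\label{eq:f_small}
\int\log^+\frac{|f|}{MA(M)^3}\dd\mu\le\|\re G_1\|_1+\log3+3\int\log^+\frac{|G_2|}{A(M)}\dd\mu\lesssim1 .
\end{equation}
Let $T^2$ be the upper bound in Claim \ref{claim:small_measure}. Then $M\le T$, $\kappa\lesssim T^2\lesssim\kappa Y$ and $A(T)\lesssim Y$. Also $A(M)\le A(T)\big(1+2\log(T/M)\big)$, and so
\[
MA(M)^3\lesssim TA(T)^3\lesssim\lambda:=\sqrt{\kappa Y^7}.
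\]
By \eqref{eq:f_small}, Corollary \ref{cor:scalar} applies to the class with this $\lambda$, with $N=2m\le2n$ and with an absolute constant $K$. Then $E$ is a constant multiple of $\kappa Y^7$ and $\log(6+6N/E)\lesssim Y$. This proves \eqref{eq:doubling}.

For the lower bound, choose the signs $x_0,\dots,x_{k-1}$ freely, put $x_{n-1-j}=x_j$ for $j<k$, and let all remaining coefficients be $1$. Each of these $2^k$ polynomials satisfies
\[
(1-z)P(z)=g(z)-z^ng(1/z),\qquad g(z):=z^k+(1-z)\sum_{j<k}x_jz^j .
\]
Here $g(1)=1$ and $\deg g\le k$. The rational function $h(z)=z^ng(1/z)/g(z)$ has modulus one on $\bT$. For $0<t<1$ the argument principle shows that $1-th$ has equally many zeros and poles in $\bD$, so the polynomial $g(z)-tz^ng(1/z)$ has at most $k$ roots there. Letting $t\to1$ and using Hurwitz's theorem, we see that $P$ has at most $k$ roots in $\bD$.
\end{proof}

\section{Polynomials of small Mahler measure}\label{sec:mahler}

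For part (i) of Theorem \ref{thm:mahler} we take the weight $U$ from a fixed net.

\begin{proposition}\label{prop:net}
For all $d\ge1$ and all real $J\ge1$ there is a set $\cW$ of at most $e^{CJ}$ real trigonometric polynomials of mean zero with the following property. For each non-zero $f\in\bC[z]$ of degree at most $d$, some $w\in\cW$ satisfies $\|u_f-w\|_1\le d/J$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:mahler}(i)]
Put $\delta=T/\sqrt d\in[d^{-1/2},\frac12]$ and apply Proposition \ref{prop:net} with $J=4d/\log(1/\delta)\ge1$. Fix $w\in\cW$. Let $h$ be the polynomial with $h(0)=0$ and $\re h=w$ on $\bT$, and put $U=e^{-h}$. If $M(f)\le T$ and $\|u_f-w\|_1\le d/J$, then
\[
\int\log^+\frac{|Uf|}T\dd\mu\le\|u_f-w\|_1\le\frac14\log\frac1\delta .
\]
So Corollary \ref{cor:scalar} applies to these $f$, with $N=d+1$ and $E=16T^2/\delta=16\delta d$. Summing over $w$ we get
\[
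\log\cN(d,T)\lesssim J+\delta d\log(1/\delta)\lesssim d/\log(1/\delta).\qedhere
\]
\end{proof}

For part (ii) we use no weight. Instead, we apply Lemma \ref{lemma:prediction} to a vector of derivatives of $f$. The longer this vector is, the smaller is the relation $a$ that we can find.

\begin{proposition}\label{prop:relation}
Let $s\ge1$ and let $S\in\bC[z]^{s+1}$ with $S(0)\ne0$. There is $a\in H^2(\bC^{s+1})$ such that
\[
a\cdot S=0,\qquad|a(0)|=1,\qquad\|a\|_2\le\big(M(S)/|S(0)|\big)^{1/s}.
\]
\end{proposition}

Propositions \ref{prop:net} and \ref{prop:relation} are proved in Section \ref{sec:aux}. We also need a classical estimate for logarithmic derivatives.

\begin{claim}\label{claim:log_derivative}
If $g\ne0$ is a polynomial of degree at most $d$, then $\int|Dg/g|^{1/2}\dd\mu\lesssim\sqrt d$.
\end{claim}

\begin{proof}
We have $Dg/g=\sum_\alpha z/(z-\alpha)=\Sigma_1+\Sigma_2$, where $\Sigma_1$ runs over the roots with $|\alpha|\ge1$. The function $d/2-\Sigma_1$ has non-negative real part in $\bD$ and equals $d/2$ at the origin. On $\bT$ we have $\overline{\Sigma_2}=\sum_{|\alpha|<1}(1-\bar\alpha z)^{-1}$, and the last sum has non-negative real part in $\bD$ and is at most $d$ at the origin. Apply fact (b) to both functions.
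\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mahler}(ii)]
In this proof the constants may depend on $\eps$. Put $T=d^{1/2-\eps}$ and $s=\lceil1/\eps\rceil$. At the cost of a factor $d+1$, we count only polynomials with $f(0)\ne0$. Let $\cX\subset\bZ^{d+1}$ be the set of their coefficient vectors, and attach to $f$ the vector
\[
S=(S_0,\dots,S_s),\qquad S_j=d^{-j}D^jf .
\]
Then \eqref{eq:triangular} holds with $v_m=\big(1,m/d,\dots,(m/d)^s\big)$. If $f$ is not constant, then
\[
|S|\le\sqrt{s+1}\,|f|\prod_{j<s}\max\Big\{1,\frac{|DS_j|}{d\,|S_j|}\Big\}\qquad\text{a.e.\ on }\bT .
\]
By Claim \ref{claim:log_derivative} we get $M(S)\le R:=CT$, and this bound is trivial for constant $f$. Let $e$ be the map given by Lemma \ref{lemma:prediction}. We will show that its values are sparse vectors with entries of polynomial size.

The relation $a=\phi_S\,(-S_1,S_0,0,\dots,0)$ has $\|a\|_2\le R$ and $a(0)\cdot v_m=f(0)m/d$. Hence $|e_m|\le2R^2d$ for $m\ge1$. Also $|e_0|\le2T$, because $|f(0)|\le M(f)$ for every $f$.

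Next we take $a$ from Proposition \ref{prop:relation}, noting that $|S(0)|=|f(0)|\ge1$. With $p(t)=\sum_ja_j(0)t^j$, Lemma \ref{lemma:prediction} gives
\begin{equation}\label{eq:indicial}
\sum_{m=0}^d|p(m/d)|^2e_m^2\le4R^{2+2/s}\lesssim d^{1-2\eps+1/s}\le d^{1-\eps}.
\end{equation}
The coefficient vector of $p$ has norm one, so $M(p)\ge2^{-s}$. For $t\in[0,1]$ and $\tau\in\bC$ we have
\[
|t-\tau|\ge\tfrac12\max\{1,|\tau|\}\min\{1,|t-\tau|\}.
\]
Put $\rho=d^{-\eps/(3s)}$. It follows that $|p(m/d)|\ge4^{-s}\rho^s=4^{-s}d^{-\eps/3}$ unless $m/d$ is within $\rho$ of a root of $p$. There are at most $s(2\rho d+1)$ such exceptional $m$. By \eqref{eq:indicial}, the number of non-zero entries of the integer vector $e$ is therefore
\[
\lesssim\rho d+d^{2\eps/3}d^{1-\eps}\lesssim d^{1-\eps/(3s)}\le d^{1-2\eps^2/9},
\]
where we used $s\le3/(2\eps)$. The position and the value of each non-zero entry can be chosen in $\mathcal O(d^3)$ ways. As $e$ is injective, $\log|\cX|\lesssim d^{1-2\eps^2/9}\log(2d)\lesssim d^{1-\eps^2/5}$.
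\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
It suffices to show that, for each $L=1,2,4,\ldots$ less than $n$, a given $L$-prefix extends to at most $\exp(CT^4\log^3n)$ prefixes of length $2L$. Put $\rho=1-1/(4L)$ and $r=\rho^2$.

Let $P$ be one of our polynomials and put $g(z)=P(\rho z)$. Since $|P(0)|=1$ and $|P|\le n$ on $\bT$, Jensen's formula shows that $B_g$ has degree at most $4L\log n$. So $B_g(\rho z)$ is a quotient of two polynomials of at most this degree, and Claim \ref{claim:log_derivative} applies to both. Further, $M(g)\ge1$, so $\re H_g\le\log n$ in $\bD$. The Schwarz--Pick inequality gives $|H_g'(z)|\le2(\log n-\re H_g(z))/(1-|z|^2)$, and the mean of the right side over $|z|=\rho$ is at most $8L\log n$. As $Dg/g=DB_g/B_g+DH_g$, we obtain
\[
\int\Big|\frac{DP}{P}(rz)\Big|^{1/2}\dd\mu(z)\lesssim\sqrt{L\log n}.
\]
Together with $M(P(r\,\cdot))\le M(P)\le T$, this shows that the vector
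\[
S(z)=\Big(P(rz),\ \frac{(DP)(rz)}{L\log n}\Big)
\]
has $M(S)\lesssim T$.

Choose one $P$ for each extension of the given prefix. Apply Lemma \ref{lemma:prediction} with $N=2L$, $v_m=r^m\big(1,m/(L\log n)\big)$ and $a=\phi_S\,(-S_1,S_0)$. For $m<L$ we have $e_m=0$, and for $L\le m<2L$ we have $|a(0)\cdot v_m|\ge1/(4\log n)$. Thus $\sum e_m^2\lesssim T^4\log^2n$, and \eqref{eq:lattice} finishes the proof.
\end{proof}

\section{Predicting the coefficients}\label{sec:prediction}

We attach to each prefix the value of an extremal problem in $H^2$. This value grows with the length of the prefix and never exceeds $R^2$. Our guess for the next coefficient is the one that makes it grow the least.

\begin{proof}[Proof of Lemma \ref{lemma:prediction}]
For $x\in\cX$ and $0\le m\le N$, let $\mathcal A_m(x)$ be the set of all $g\in H^2(\bC^q)$ such that
\[
g\equiv\phi S^x\pmod{z^m}\quad\text{for some scalar power series $\phi$ with $\phi(0)=1$.}
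\]
These are closed affine subspaces which decrease with $m$, and all of them contain $\phi_{S^x}S^x$. By \eqref{eq:triangular}, the space $\mathcal A_m(x)$ depends only on $x_0,\dots,x_{m-1}$. Let $g_m(x)$ be its element of least norm. Then $g_0(x)=0$, and $\|g_N(x)\|_2\le R$ by fact (a). Since $g_{m+1}(x)\in\mathcal A_m(x)$, the difference $g_{m+1}(x)-g_m(x)$ is orthogonal to $g_m(x)$. Denoting its norm by $\sigma_m(x)$, we get
\begin{equation}\label{eq:pythagoras}
\sum_{m=0}^{N-1}\sigma_m(x)^2=\|g_N(x)\|_2^2\le R^2 .
\end{equation}

For each $m<N$ and each $m$-prefix that occurs in $\cX$, fix an element $y\in\cX$ with this prefix for which $\sigma_m(y)$ is least. For all $x$ with this prefix put $e_m(x)=x_m-y_m$. The map $e$ is injective, since $x_m$ is determined by $e_m(x)$ and $x_0,\dots,x_{m-1}$.

Now suppose that $a\cdot S^x=0$. Then $a\cdot g_{m+1}(x)\equiv0\pmod{z^{m+1}}$. On the other hand, by \eqref{eq:triangular},
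\[
a\cdot g_{m+1}(y)\equiv\phi\;a\cdot(S^y-S^x)\equiv-e_m(x)\,\big(a(0)\cdot v_m\big)z^m\pmod{z^{m+1}}
\]
for some $\phi$ with $\phi(0)=1$. A Taylor coefficient of an $H^1$ function is bounded by its norm. Since $g_m(x)=g_m(y)$, we conclude that
\[
|a(0)\cdot v_m|\,|e_m(x)|\le\big\|a\cdot\big(g_{m+1}(x)-g_{m+1}(y)\big)\big\|_1\le\|a\|_2\big(\sigma_m(x)+\sigma_m(y)\big)\le2\|a\|_2\,\sigma_m(x).
\]
It remains to square, sum over $m$ and use \eqref{eq:pythagoras}.
\end{proof}

\section{Proof of Proposition \ref{prop:modulus}}\label{sec:modulus}

Suppose that $P$ and $Q$ have a common prefix. We will see that $V*(u_P-u_Q)$ varies slowly except near the places where $B_PB_Q$ varies quickly, and that there are only $\mathcal O(\kappa)$ such places.

We first define $V$. Let $K_L$ be the Fej\'er kernel, so that $\widehat K_L(j)=\max\{0,1-|j|/L\}$ and $\|K_L\|_1=1$. The kernel $V_0:=6K_{3m/4}-5K_{5m/8}$ has $\|V_0\|_1\le11$, and $\widehat V_0(j)=1$ for $|j|\le5m/8$. Put
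\[
b:=\Big\lfloor\frac m{16Y}\Big\rfloor\ge\frac m{32Y},\qquad\Delta(\theta):=\frac1{2b+1}\sum_{|j|\le b}e^{ij\theta},\qquad V:=V_0\,\Delta^Y .
\]
The Fourier coefficients of $\Delta^Y$ sum to one and vanish for $|j|>m/16$. Hence $\widehat V(j)=1$ for $|j|\le m/2$, and $\widehat V(j)=0$ for $|j|>13m/16$. Since $|\Delta(\theta)|\le\min\{1,\pi/((2b+1)|\theta|)\}$ for $|\theta|\le\pi$, we also have
\begin{equation}\label{eq:kernel}
\|V\|_1\le11,\qquad\int_{2\pi/b\le|\theta|\le\pi}|V|\dd\mu\le11\cdot4^{-Y}.
\end{equation}
Divide $\bT$ into $100b$ equal arcs, which we call \emph{cells}.

\begin{claim}\label{claim:variation}
Let $P,Q\in\cC$ satisfy $\|u_P-u_Q\|_1\le2n/\kappa$, and put $w=V*(u_P-u_Q)$. There is a union $\Omega^*$ of $\mathcal O(\kappa)$ cells such that
\[
\int_{\bT\setminus\Omega^*}|w'(\theta)|\dd\mu(\theta)\lesssim\kappa .
\]
\end{claim}

\begin{proof}[Proof of Proposition \ref{prop:modulus}]
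By Proposition \ref{prop:net} with $d=n$ and $J=\kappa$, we can divide $\cC$ into $e^{C\kappa}$ parts in each of which $\|u_P-u_Q\|_1\le2n/\kappa$. Consider one part and fix a member $Q$ of it. It suffices to cover the functions $w=V*(u_P-u_Q)$, with $P$ in this part, by $\exp(C\kappa Y^2)$ balls of radius $\mathcal O(1)$ in $L^1$. Each $w$ is a real trigonometric polynomial of degree less than $m$, and $\|w\|_1\lesssim n/\kappa\le2^Y$.

The set $\Omega^*$ of Claim \ref{claim:variation} consists of $\mathcal O(\kappa)$ out of at most $100n$ cells. There are at most $\exp(C\kappa Y)$ such sets, so we may assume that $\Omega^*$ is fixed.

Cut $\bT\setminus\Omega^*$ into $\mathcal O(\kappa)$ arcs of length at most $2\pi/\kappa$, and on each arc replace $w$ by its mean. By Claim \ref{claim:variation}, the total error in $L^1$ is $\mathcal O(1)$.

On each cell of $\Omega^*$, replace $w(\theta)$ by its Taylor polynomial of degree $t-1$ at the left endpoint, where $t=20Y$. The length $\ell$ of a cell satisfies $\ell m\le3Y$. By the integral form of the remainder and Bernstein's inequality $\|w^{(t)}\|_1\le m^t\|w\|_1$, the total error in $L^1$ is at most
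\[
\frac{\ell^t}{t!}\|w^{(t)}\|_1\le\Big(\frac{3eY}{t}\Big)^t\|w\|_1\le2^{-20Y}\|w\|_1\lesssim1 .
\]
So all the functions $w$ lie within $\mathcal O(1)$ of a ball of radius $\mathcal O(2^Y)$ in a fixed subspace of $L^1$ of dimension $\mathcal O(\kappa Y)$. By fact (d), this ball has a $1$-net with at most $\exp(C\kappa Y^2)$ points.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:variation}]
Put
\[
G=H_P-H_Q=\sum_{j\ge1}g_jz^j,\qquad\Theta=B_PB_Q,\qquad W=B_P\,DB_Q-B_Q\,DB_P .
\]
By fact (c) we have $\|W\|_1\le2k$. Since $P/Q\equiv1\pmod{z^m}$, we have $DP/P\equiv DQ/Q\pmod{z^m}$. In view of \eqref{eq:factorization}, this means that $\Theta\,DG\equiv W\pmod{z^m}$. We replace $DG$ by the polynomial
\[
F:=\sum_{j=1}^{2m}\min\{j,2m-j\}\,g_jz^j=2m\,(e^{im\theta}K_m)*(u_P-u_Q).
\]
It has the same $m$-prefix as $DG$, and $\|F\|_1\le4n^2/\kappa\le2^Y\kappa$ by \eqref{eq:parameters}. Thus
\begin{equation}\label{eq:linear_identity}
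\Theta F=W+z^mZ
\end{equation}
with $Z$ analytic in the closed disk. Also $w'=\re(i\,V*DG)=\re(i\,V*F)$, so it is enough to estimate $V*F$.

We would like to divide \eqref{eq:linear_identity} by $\Theta$ without lowering the frequencies of $z^mZ$ by much. Let $\Theta_b=K_b*\Theta$, so that $|\Theta_b|\le1$, and define on $\bT$
\[
\omega=1-\Theta\overline{\Theta_b},\qquad\psi=\overline{\Theta_b}\sum_{j=0}^{Y-1}\omega^j,\qquad\Omega=\big\{|\omega|>\tfrac12\big\}.
\]
Then $|\omega|=|\Theta-\Theta_b|\le2$ and $\psi\Theta=1-\omega^Y$. All frequencies of $\psi$ are at least $-Yb\ge-m/16$. So all frequencies of $\psi z^mZ$ are at least $15m/16$, and $V*(\psi z^mZ)=0$. Multiplying \eqref{eq:linear_identity} by $\psi$, we find that
\[
V*F=V*\Phi,\qquad\Phi:=\psi W+\omega^YF .
\]
Outside $\Omega$ we have $|\psi|\le2$ and $|\omega|^Y\le2^{-Y}$. On $\Omega$ both $|\psi|$ and $|\omega|^Y$ are at most $2^Y$. Therefore
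\[
\int_{\bT\setminus\Omega}|\Phi|\dd\mu\lesssim\kappa,\qquad\int_\Omega|\Phi|\dd\mu\lesssim4^Y\kappa .
\]
Let $\Omega^*$ be the union of the cells within arc distance $2\pi/b$ of $\Omega$. By \eqref{eq:kernel},
\[
\int_{\bT\setminus\Omega^*}|V*\Phi|\dd\mu\le11\int_{\bT\setminus\Omega}|\Phi|\dd\mu+11\cdot4^{-Y}\int_\Omega|\Phi|\dd\mu\lesssim\kappa .
\]

It remains to check that only $\mathcal O(\kappa)$ cells meet $\Omega$, since then $\Omega^*$ also consists of $\mathcal O(\kappa)$ cells. The Blaschke product $\Theta$ has degree at most $2k$. By fact (c), its total variation on $\bT$ is at most $4\pi k$, and
\begin{equation}\label{eq:fejer}
\|\Theta-\Theta_b\|_2^2=\sum_j\min\{1,j/b\}^2\,|\widehat\Theta(j)|^2\le2k/b .
\end{equation}
There are $\mathcal O(\kappa)$ cells on which the variation of $\Theta$ exceeds $1/8$. By Bernstein's inequality, the variation of $\Theta_b$ on a cell is at most $2\pi/100<1/8$. So if any other cell meets $\Omega$, then $|\Theta-\Theta_b|>1/4$ on all of it. By \eqref{eq:fejer}, there are at most $3200k$ cells of this kind.
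\end{proof}

\section{Proofs of Propositions \ref{prop:net} and \ref{prop:relation}}\label{sec:aux}

\begin{proof}[Proof of Proposition \ref{prop:net}]
Let $\mathcal T_L$ be the space of real trigonometric polynomials of mean zero and degree less than $L$. We first show that for each integer $L\ge1$ there is $u_L\in\mathcal T_L$ with
\begin{equation}\label{eq:jackson}
\|u_f-u_L\|_1\le2d/L .
\end{equation}
Put $c_j=1/L-j/(2L^2)$ for $0\le j\le L$ and $c_j=1/(2j)$ for $j\ge L$. This sequence is convex and decreases to zero. Hence $\sum_jc_{|j|}e^{ij\theta}$ is the Fourier series of a non-negative integrable function $h$ \cite[Chapter~V, Theorem~1.5]{zygmund}, and $\|h\|_1=1/L$. The function $-\log|1-e^{i\theta}|$ has Fourier series $\sum_{j\ne0}e^{ij\theta}/(2|j|)$, so it differs from $h-1/L$ by an element of $\mathcal T_L$. Its distance from $\mathcal T_L$ in $L^1$ is therefore at most $2/L$. Rotating, and convolving with a Poisson kernel, we get the same bound for $\log|1-\gamma e^{i\theta}|$ whenever $|\gamma|\le1$. Summing over the terms in \eqref{eq:factorization} gives \eqref{eq:jackson}.

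Let $I$ be the power of two with $3J\le I<6J$. Since $u_1=0$, the function $u_I$ is the sum of the differences $u_{2L}-u_L$ over $L=1,2,4,\dots,I/2$. Each difference lies in the ball of radius $3d/L$ in $\mathcal T_{2L}$, a space of dimension less than $4L$. By fact (d), this ball has a $(dL/I^2)$-net with at most $(7I^2/L^2)^{4L}$ points. Let $\cW$ consist of all sums of one point from each net. Then $u_f$ is within $2d/I+d/I\le d/J$ of $\cW$, and
\[
\log|\cW|\le\sum_{L=1,2,4,\dots,I/2}4L\log(7I^2/L^2)\lesssim J .\qedhere
\]
\end{proof}

For the last proof we need the matrix Fej\'er--Riesz theorem \cite{rosenblum}. It states that a matrix-valued trigonometric polynomial which is positive definite at every point of $\bT$ equals $Q^*Q$ on $\bT$, where $Q$ is a square matrix of polynomials and $\det Q$ has no zeros in the closed unit disk.

\begin{proof}[Proof of Proposition \ref{prop:relation}]
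Dividing $S$ by the greatest common divisor $g$ of its entries does not change the relations $a\cdot S=0$. It does not increase $M(S)/|S(0)|$ either, because $M(g)\ge|g(0)|$. So we may assume that the entries of $S$ are coprime.

As $\bC[z]$ is a principal ideal domain, $S$ is then the first row of a matrix $\Gamma\in\mathrm{SL}_{s+1}(\bC[z])$. Let $A$ be the matrix formed by the last $s$ columns of $\Gamma^{-1}$. Each of these columns $c$ satisfies $c\cdot S=0$. By Cramer's rule, the $s\times s$ minors of $A$ are the entries of $S$, up to sign. The Cauchy--Binet formula now gives
\[
\det\big(A(z)^*A(z)\big)=|S(z)|^2>0\qquad\text{for all }z\in\bC .
\]
Write $A^*A=Q^*Q$ on $\bT$ by the Fej\'er--Riesz theorem. Then $|\det Q|=|S|$ on $\bT$, and Jensen's formula gives $|\det Q(0)|=M(S)$. The matrix $\Lambda=AQ^{-1}$ is analytic in the closed disk, satisfies $\Lambda^*\Lambda=\mathrm{Id}$ on $\bT$, and has
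\[
\det\big(\Lambda(0)^*\Lambda(0)\big)=|S(0)|^2/M(S)^2 .
\]
Hence some unit vector $\xi\in\bC^s$ satisfies $|\Lambda(0)\xi|\ge\big(|S(0)|/M(S)\big)^{1/s}$. The vector $a=\Lambda\xi/|\Lambda(0)\xi|$ has all the required properties.
\end{proof}

\end{document}
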